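# Limit Laws and Bootstrap Validity for Multivariate Wasserstein Goodness-of-Fit Tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the null fluctuations of the squared 2-Wasserstein goodness-of-fit statistic in every dimension $d\ge2$, with known or estimated parameters, for positive Lipschitz densities on bounded convex or $C^{1,1}$ domains. The limit is a Gaussian quadratic form for $d=2,3$ and is normal for $d\ge4$. In this setting we settle the conjecture of Hallin, Mordant and Segers on the parametric bootstrap. It is true for $d\le4$. For $d\ge5$ it holds if and only if the true parameter is a critical point of $\theta\mapsto\int\rho_\theta^{1-2/d}$, where $\rho_\theta$ is the model density. Dividing the statistic by an estimate of this integral makes the bootstrap valid in all dimensions. We also give a necessary and sufficient condition for the uniform law of large numbers in Wasserstein distance, and show that this law then holds almost surely.

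## 1. Introduction

The Wasserstein distance between the empirical distribution $\hat P_n$ and a fitted distribution $P_{\hat\theta_n}$ provides a goodness-of-fit (GoF) statistic in any dimension. Hallin, Mordant and Segers (2021), henceforth HMS, developed the resulting tests and calibrated them by the parametric bootstrap. Their main theorem states that $\mathbb E W_p^p(\hat P_n,P)\to0$ uniformly over families with uniformly integrable $p$th moments. It follows that the statistic and its critical values vanish locally uniformly in the parameter, so that the tests are consistent.

The level of the tests depends on fluctuations of smaller order, which that theorem does not reach. HMS left three questions open:

1. What is the null limit distribution when $d\ge2$?
2. Is the parametric bootstrap asymptotically valid, as they conjectured?
3. Does their theorem have an almost sure version?

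We answer the third question in general. We answer the first two for $p=2$ and all $d\ge2$, under Assumption 1 below.

Section 2 treats simple null hypotheses and Section 3 parametric families. Appendix A sharpens the uniform law of large numbers. Appendix B contains the main tool, a moment bound for optimal potentials. Appendices C and D cover $d\le4$ and $d\ge5$.

### 1.1. Setting and optimal potentials

**Assumption 1.** The set $\Omega\subset\mathbb R^d$, $d\ge2$, is bounded, open and connected, and it is convex or has a $C^{1,1}$ boundary. The distribution $P$ on $\Omega$ has a Lipschitz density $\rho$ that is bounded away from zero.

Let $X_1,X_2,\dots$ be i.i.d. with law $P$. We write $Pf=\int f\,dP$ and $\mathbb G_n=\sqrt n(\hat P_n-P)$, and $\mathbb G$ is the $P$-Brownian bridge.

Let $\lambda_1\le\lambda_2\le\dots$ be the nonzero eigenvalues of $-\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$ with Neumann boundary conditions. Let $e_k$ be the eigenfunctions, orthonormal in $L^2(P)$, and put $Gg=\sum_k\lambda_k^{-1}P(ge_k)e_k$.

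Throughout,
$$
r=n^{-1/d},\qquad
\tau=\begin{cases}n^{-1/2},&d=2,3,\\ (\log n/n)^{1/2},&d=4,\\ r^2,&d\ge5,\end{cases}
\qquad s_n=\frac{\tau}{\sqrt n}.
$$

Let $Q$ have a density bounded above and below on $\Omega$, and let $\nu$ have finitely many atoms $y_i\in\Omega$. The optimal map from $Q$ to $\nu$ is $S=\mathrm{id}+\xi$, where $\xi=\nabla\psi$ and
$$\psi(x)=\max_i\{\varphi_i-\tfrac12|x-y_i|^2\}$$
for suitable weights $\varphi_i$. We normalize by $P\psi=0$. The function $\varphi(y)=\inf_{x\in\Omega}\{\psi(x)+\frac12|x-y|^2\}$ satisfies $\varphi(y_i)=\varphi_i$ and $\inf_\Omega\psi\le\varphi\le\psi$ on $\Omega$. Moreover,
$$
\varphi(y)-\psi(x)\le\tfrac12|x-y|^2,\qquad \varphi(S)=\psi+\tfrac12|\xi|^2,\qquad \tfrac12W_2^2(\nu,Q)=\nu\varphi-Q\psi. \tag{1}
$$

### 1.2. Asymptotic theory: earlier work and remaining problems

The central limit theorem of del Barrio and Loubes (2019) degenerates under the null hypothesis. Ledoux (2019) obtained a null limit for heat-smoothed empirical measures when $d\le3$.

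The closest results are those of Feng and Mordant (2026) for $d\le4$ and Feng (2026) for $d\ge5$. They give the limit law of the unsmoothed cost for the uniform distribution on the flat torus, where there is no boundary, no variation of the density and no parameter. We use the same approximating U-statistic as the former. From the latter we take the scheme that combines interpolation of masses, a random walk on cells and a martingale limit theorem.

Our estimates come from Proposition 2 below. Its linearization step follows the PDE approach of Ambrosio, Stra and Trevisan (2019) and Goldman and Huesmann (2022). Rates and stability for potentials are studied by González-Sanz, Mordant and Sheng (2026) and Letrouit and Manole (2026). Here we need bounds in every $L^q$, up to the boundary and with no logarithmic loss.

We use one known result on the mean. For $d\ge5$ there is $c_d\in(0,\infty)$ such that, for samples from any compactly supported distribution $\mu$ with density $f$,
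$$
n^{2/d}\,\mathbb EW_2^2(\hat\mu_n,\mu)\to c_d\int f^{1-2/d}. \tag{2}
$$
Upper and lower bounds of this form go back to Barthe and Bordenave (2013) and Dereich, Scheutzow and Schottstedt (2013). The equality of the two constants is recent; see Huesmann and Wachtel (2026, Theorem 1.1 and Eq. (1.3)) and the source cited there. For $d\ge5$ we put
$$\chi=\tfrac{c_d}{2}\bigl(1-\tfrac2d\bigr)\rho^{-2/d}.$$

Our limit theorems do not cover $p\neq2$ or unbounded supports, such as the Gaussian and Gumbel models simulated in HMS. For $d\ge5$ we obtain the exact order of the variance but not its leading constant.

## 2. Limit laws for simple null hypotheses

Put $T_n=W_2^2(\hat P_n,P)$ and $M_n=(T_n-\mathbb ET_n)/s_n$.

**Theorem 1.** *Let Assumption 1 hold.*

*(i) If $d\in\{2,3\}$, then $M_n\rightsquigarrow\sum_k\lambda_k^{-1}\{(\mathbb Ge_k)^2-1\}$, jointly with $\mathbb G_ng\rightsquigarrow\mathbb Gg$ for any finite set of functions $g\in L^2(P)$.*

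*(ii) If $d=4$, then $M_n\rightsquigarrow\mathcal N(0,|\Omega|/(16\pi^2))$, and $M_n$ is asymptotically independent of any such finite set of variables $\mathbb G_ng$.*

*(iii) If $d\ge5$, then $\operatorname{Var}M_n$ is bounded, and there is $c>0$ such that, for every centred $g\in L^2(P)$,*
$$
\liminf_n\operatorname{Var}(M_n+\mathbb G_ng)\ge c,\qquad
\frac{M_n+\mathbb G_ng}{\{\operatorname{Var}(M_n+\mathbb G_ng)\}^{1/2}}\rightsquigarrow\mathcal N(0,1),\qquad
\operatorname{Cov}(M_n,\mathbb G_ng)\to P(g\chi).
$$

The proof is in Appendices C and D. The limit in dimension four depends on $P$ only through the volume of its support. The covariance in (iii) vanishes for constant densities, and so is invisible in the torus results. It is this term that governs the bootstrap.

## 3. The parametric bootstrap for general parametric families

Let $\mathcal M=\{P_\vartheta:\vartheta\in\Theta\}$, with $\Theta\subset\mathbb R^l$ open, be a family with densities $\rho_\vartheta$ on $\Omega$. Let $\theta$ be the true parameter.

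**Assumption 2.** The distribution $P=P_\theta$ satisfies Assumption 1. For a bounded score $\dot\ell$ with nonsingular $\mathcal I=P(\dot\ell\dot\ell^\top)$,
$$\sup_\Omega|\rho_{\theta+t}/\rho_\theta-1-t^\top\dot\ell|=o(|t|),\qquad t\to0.$$
The estimator is regular and asymptotically linear:
$$\zeta_n:=\sqrt n(\hat\theta_n-\theta)=\mathbb G_n\iota+o_P(1),$$
where $\iota$ is centred and square integrable, and $P(\iota\dot\ell^\top)$ is the identity matrix.

The test statistic is $T_{\mathcal M,n}=W_2^2(\hat P_n,P_{\hat\theta_n})$. Let $F_{n,\vartheta}$ be its distribution function under $P_\vartheta^n$, and let $c_{n,\vartheta}(\alpha)$ be the $(1-\alpha)$-quantile, $0<\alpha<1$. The test rejects if $T_{\mathcal M,n}\ge c_{n,\hat\theta_n}(\alpha)$.

HMS conjectured that, for regular models and estimators, the random size
$$\alpha_n=1-F_{n,\theta}\bigl(c_{n,\hat\theta_n}(\alpha)\bigr)$$
satisfies $P^n[\alpha_n\le\alpha+\varepsilon]\to1$ for all $\varepsilon>0$.

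We call the bootstrap *valid* if $\sup_t|F_{n,\hat\theta_n}(t)-F_{n,\theta}(t)|\to0$ and $\alpha_n\to\alpha$ in probability, and the rejection probability tends to $\alpha$. Define
$$I(\vartheta)=\int_\Omega\rho_\vartheta^{1-2/d},\qquad\text{and for }d\ge5,\qquad b=c_d\nabla I(\theta)=2P(\dot\ell\chi).$$

**Theorem 2.** *Let Assumption 2 hold.*

*(i) If $d\le4$, or if $d\ge5$ and $b=0$, the bootstrap is valid.*

*(ii) If $d\ge5$ and $b\ne0$, the conjecture fails: $\liminf_nP^n[\alpha_n>1-\varepsilon]>0$ for every $\varepsilon>0$. Put $\sigma_{n,\pm}^2=\operatorname{Var}(M_n\pm\frac12b^\top\mathbb G_n\iota)$ and $z_\alpha=\Phi^{-1}(1-\alpha)$, with $\Phi$ the standard normal distribution function. The rejection probability is*
$$1-\Phi(z_\alpha\sigma_{n,+}/\sigma_{n,-})+o(1),\qquad\text{and}\qquad\sigma_{n,+}^2-\sigma_{n,-}^2\to2b^\top P(\iota\chi).$$

*(iii) For every $d\ge2$, the bootstrap is valid for the statistic $T_{\mathcal M,n}/I(\hat\theta_n)$.*

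For an efficient estimator, $2b^\top P(\iota\chi)=b^\top\mathcal I^{-1}b$. In case (ii) with $\alpha<1/2$, the test is then strictly conservative. Robins, van der Vaart and Ventura (2000) described this effect for asymptotically normal statistics whose mean depends on the parameter. Other estimators make the test reject too often.

**Example.** Let $d\ge5$, $\Omega=(-\frac12,\frac12)^d$ and $\rho_\vartheta(x)=1+\vartheta x_1$ for $|\vartheta|<2$. The function $I$ is even and strictly concave, so the conjecture fails at every $\theta\ne0$.

At such $\theta$, the function $\chi$ is not in $\operatorname{span}\{1,\dot\ell\}=\operatorname{span}\{1,1/\rho\}$. Hence there is a bounded centred $f$ with $P(f\dot\ell)=1$ and $bP(f\chi)<0$. The moment estimator based on $f$ has influence function $\iota=f$. With this estimator and $\alpha<1/2$, the lower limit of the type I error exceeds $\alpha$.

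The proof of Theorem 2 starts from the effect of estimation on the statistic.

**Proposition 1.** *Under Assumption 2, up to an error $o_P(s_n)$,*
$$
T_{\mathcal M,n}-T_n=\begin{cases}
n^{-1}\{-2\zeta_n^\top\mathbb G_n(G\dot\ell)+\zeta_n^\top P(\dot\ell\,G\dot\ell^\top)\zeta_n\},&d\le4,\\
\tfrac12s_n\,b^\top\zeta_n,&d\ge5.\end{cases}
$$

*Proof.* By tightness, it suffices to work on the event $\{|\zeta_n|\le A\}$. Put $\gamma=\rho_{\hat\theta_n}/\rho-1$ on this event and $\gamma=0$ elsewhere. Let $\psi_t$ be the potential from $Q_t=(1+t\gamma)P$ to $\hat P_n$.

By (1), the convex function $t\mapsto W_2^2(\hat P_n,Q_t)$ has subgradient $-2P(\gamma\psi_t)$. Therefore
$$T_{\mathcal M,n}-T_n=-2\int_0^1P(\gamma\psi_t)\,dt.$$
Proposition 2(i) allows us to replace $\gamma$ by $n^{-1/2}\zeta_n^\top\dot\ell$ at a cost $o_P(s_n)$. By Corollary 1 and Lemma 4, up to $o(\tau)$ in mean, $P(\dot\ell\psi_t)$ equals $(\hat P_n-Q_t)(G\dot\ell)$ if $d\le4$, and $-r^2b/4$ if $d\ge5$. These errors are $O(\tau)$ uniformly in $t$, so we may integrate over $t$. ∎

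*Proof of Theorem 2.* Put $Y_n=(T_{\mathcal M,n}-\mathbb ET_n)/s_n$, where the centring is always computed at $\theta$. The model is locally asymptotically normal with central sequence $\mathbb G_n\dot\ell$ (van der Vaart, 1998, Theorem 7.2).

Suppose that under $\theta$ the variable $Y_n$ has a continuous limit law and is asymptotically independent of $\mathbb G_n\dot\ell$. By Le Cam's third lemma, $Y_n$ has the same limit under $\theta+h_n/\sqrt n$ for every bounded sequence $h_n$. Pólya's theorem gives
$$\sup_{|h|\le A}\sup_t|F_{n,\theta+h/\sqrt n}(t)-F_{n,\theta}(t)|\to0.$$
Since $\zeta_n$ is tight and the limit is continuous, the bootstrap is valid. This is the usual argument (Beran, 1997), and it may be applied along subsequences.

For $d=2,3$, Theorem 1 and Proposition 1 give
$$
Y_n\rightsquigarrow\sum_k\lambda_k^{-1}\bigl[\{\mathbb G(e_k-\iota^\top P(\dot\ell e_k))\}^2-1\bigr].
$$
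Each Gaussian variable in this series is uncorrelated with $\mathbb G\dot\ell$, by regularity of the estimator. The operator of the quadratic form is a finite-rank perturbation of $G$. It is thus nonzero, and the limit law is continuous. For $d=4$ we have $Y_n=M_n+o_P(1)$, and Theorem 1(ii) applies. This proves (i) for $d\le4$.

Let $d\ge5$, and pass to a subsequence along which $\operatorname{Var}M_n$ converges. By Theorem 1(iii), $(M_n,\mathbb G_n\iota,\mathbb G_n\dot\ell)$ has a Gaussian limit, and $\sigma_{n,\pm}\to\sigma_\pm>0$. Now
$$Y_n=M_n+\tfrac12b^\top\mathbb G_n\iota+o_P(1)$$
has asymptotic covariance $b/2+b/2=b$ with $\mathbb G_n\dot\ell$. If $b=0$, this completes (i).

In general, $Y_n\rightsquigarrow\mathcal N(b^\top h,\sigma_+^2)$ under $\theta+h_n/\sqrt n$ whenever $h_n\to h$. Hence
$$
\frac{c_{n,\hat\theta_n}(\alpha)-\mathbb ET_n}{s_n}=b^\top\zeta_n+\sigma_+z_\alpha+o_P(1),\qquad
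\alpha_n=1-\Phi\Bigl(z_\alpha+\frac{b^\top\zeta_n}{\sigma_+}\Bigr)+o_P(1).
$$
If $b\neq0$, then $b^\top\zeta_n$ has a nondegenerate normal limit, which gives the first claim of (ii). The test rejects when
$$Y_n-b^\top\zeta_n=M_n-\tfrac12b^\top\mathbb G_n\iota+o_P(1)$$
exceeds $\sigma_+z_\alpha+o_P(1)$. This gives the rejection probability. The limit of $\sigma_{n,+}^2-\sigma_{n,-}^2$ follows from Theorem 1(iii).

For (iii), multiply $T_{\mathcal M,n}$ by $I(\theta)/I(\hat\theta_n)$. If $d\le4$, the change is $o_P(s_n)$, because $T_{\mathcal M,n}=o_P(\tau)$ by Lemma 1(a). If $d\ge5$, then $T_{\mathcal M,n}/r^2\to c_dI(\theta)$ in probability by (2) and Theorem 1. So $Y_n$ is replaced by $Y_n-b^\top\zeta_n+o_P(1)$. This variable is asymptotically $\mathcal N(0,\sigma_-^2)$ and independent of $\mathbb G_n\dot\ell$, so the argument at the start of the proof applies. ∎

## Appendix A. A characterization of uniform convergence

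In this appendix $d\ge1$ and $p\ge1$ are arbitrary, and $\mathcal M$ is any family of distributions on $\mathbb R^d$ with finite $p$th moments. Let $m_P$ be a vector of coordinatewise medians of $P$.

**Theorem 3.** *The following are equivalent.*

*(a) $\lim_{R\to\infty}\sup_{P\in\mathcal M}\int_{|x-m_P|>R}|x-m_P|^p\,dP=0$.*

*(b) $\sup_{P\in\mathcal M}\mathbb E_PW_p^p(\hat P_n,P)\to0$.*

*(c) $\sup_{P\in\mathcal M}P^\infty[\sup_{k\ge n}W_p(\hat P_k,P)>\varepsilon]\to0$ for all $\varepsilon>0$.*

*(d) $\sup_{P\in\mathcal M}P^n[W_p(\hat P_n,P)>\varepsilon]\to0$ for all $\varepsilon>0$.*

*Proof.* By translation invariance, assume $m_P=0$. Then (a)⇒(b) is Theorem 1 of HMS.

The measure $\hat P_{k+1}$ is the average of its leave-one-out versions, and $W_p^p(\cdot,P)$ is convex. So $W_p^p(\hat P_k,P)$ is a reverse submartingale, as observed by Manole and Ramdas (2023). Doob's inequality gives (b)⇒(c). Clearly (c)⇒(d).

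Assume (d), and suppose that $\mathcal M$ is not tight. After relabelling and reflecting coordinates, there is $a\in(0,1/2]$ such that for arbitrarily large $R$ some $P\in\mathcal M$ has $P(x_1\ge R)\ge a$. The function $f=\min(x_1^+/R,1)$ then has variance at least $a/2$. By the Berry–Esseen theorem, for $n\ge n_0(a)$, with probability at least $1/2$,
$$W_p(\hat P_n,P)\ge R|(\hat P_n-P)f|\ge cR\sqrt{a/n}.$$
Since $R$ is arbitrary, this contradicts (d). Hence $\mathcal M$ is tight.

Given $\varepsilon$, choose $n$ such that the probabilities in (d) are below $1/2$. Then choose $R$ with $nP(|x|>R)\le1/2$ for all $P\in\mathcal M$. With positive probability, the sample lies in $\{|x|\le R\}$ and $W_p(\hat P_n,P)\le\varepsilon$. This forces $\int_{|x|>2R}(|x|/2)^p\,dP\le\varepsilon^p$, which proves (a). ∎

## Appendix B. Moment bounds for optimal potentials

From now on Assumption 1 holds and $n$ is large. Constants do not depend on $n$. For a random function $f$ we write $\|f\|_q=(\mathbb E\int|f|^q\,dP)^{1/q}$. Norms such as $\|f\|_{L^q}$ involve no expectation.

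Put $w=r$ if $d\ge3$ and $w=r\sqrt{\log n}$ if $d=2$. The symbol $o^*(\tau)$ means $o(\tau)$ if $d\le4$ and $O(\tau)$ if $d\ge5$. Note that $n^{-1/2}\le r\le w$ and $w^2=o^*(\tau)$.

We use three standard facts.

**Extension.** The domain is Lipschitz, so the Poincaré and Sobolev inequalities hold. There is a linear extension $h\mapsto\bar h$ that is bounded on all Sobolev spaces, including the $L^q$ spaces, and has support in a fixed ball $B$. We put $h_r=\eta_r*\bar h$, where $\eta_r$ is a radial mollifier supported in $B(0,r)$.

**Elliptic regularity.** For $1<s\le2$,
$$\|Gg\|_{W^{2,s}}\le C\|g\|_{L^s}.\tag{3}$$
For the Neumann Laplacian, see Grisvard (1985, Chapters 2–3) and, for convex domains, Adolfsson and Jerison (1994). The planar convex case follows by considering $\Omega\times(0,1)$. For centred $g$, the function $h=Gg$ solves $-\Delta h=g+\nabla\log\rho\cdot\nabla h$. The last term is absorbed by interpolation, since $G$ is bounded on $L^s$.

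**Bernstein's inequality.** For $k\geq2$,
$$\|(\hat P_n-P)f\|_k\le C_k\bigl(n^{-1/2}\|f\|_{L^2(P)}+n^{-1}\sup|f|\bigr).\tag{4}$$

Call a random pair $(Q,\nu)$ *admissible* if both of the following hold:

- $Q=(1+\gamma)P$ is a probability measure with $\sup|\gamma|\le An^{-1/2}$, for a constant $A$;
- $\nu$ is a convex combination, with possibly random weights, of four empirical measures of $n$-samples from $P$.

No independence between these objects is required. In particular, $\nu=\hat P_n$ is allowed. Let $\Gamma$ be the Newtonian kernel.

**Lemma 1.** *For admissible pairs and $k\ge2$:*

*(a) $\mathbb EW_k^k(\nu,Q)\le Cw^k$;*

*(b) $\mathbb E\int_B|\Gamma*\eta_r*(\nu-Q)|^k\le C\tau^k$;*

*(c) $\mathbb E\int N^k\,d\nu\le C$, where $N(y)=1+n\nu(\bar B(y,4r))$.*

*Proof.* We have $\int N^k\,d\nu\le C+C\int\{n\nu(B(z,5r))\}^{k+1}dz$. This bound and the functionals in (a) and (b) are convex in $\nu$. We may therefore take $\nu=\hat P_n$, and (c) follows from binomial moments.

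The kernel $\Gamma*\eta_r$ is bounded by $C(|x|+r)^{2-d}$, or by a logarithm if $d=2$. Hence (4) gives (b) for $Q=P$. Changing $P$ to $Q$ adds $O(n^{-1/2})$.

Part (a) follows by a known argument (Ledoux, 2017). Let $\mu$ be a probability measure with bounded density on $\Omega$, and put $J=\nabla\Gamma*(\mu-P)$. By extension and Poincaré's inequality,
$$|(\mu-P)h|\le C\|J\|_{L^k(B)}\|\nabla h\|_{L^{k/(k-1)}(\Omega)}.$$
By the Hahn–Banach theorem, $\mu-P$ is the divergence of a field supported in $\bar\Omega$ with $L^k$ norm at most $C\|J\|_{L^k(B)}$. The Benamou–Brenier formula along $\mu+(1-t)^k(P-\mu)$ gives $W_k(\mu,P)\le C\|J\|_{L^k(B)}$. In particular,
$$W_k(Q,P)\le Cn^{-1/2}.\tag{5}$$

Partition $\Omega$ into *bins* of diameter at most $2r$ and mass of order $1/n$, using a maximal $r$-separated set. Let $\tilde P_n$ spread the empirical mass of each bin according to $P$. Then $W_k(\hat P_n,\tilde P_n)\le2r$. The average of $\nabla\Gamma(x-\cdot)$ over the bin of $y$ is at most $C(|x-y|+r)^{1-d}$ in norm. So (4) gives $\mathbb E\int_B|J|^k\le Cw^k$ for $\mu=\tilde P_n$. ∎

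**Proposition 2.** *Let $(Q,\nu)$ be admissible, $2\le q<\infty$ and $s=q/(q-1)$.*

*(i) $\|\psi\|_q\le C\tau$ and $\|\xi\|_q^2=o^*(\tau)$.*

*(ii) There is a random variable $\mathcal R$ with $\|\mathcal R\|_q=o^*(\tau)$ such that, for all $h\in W^{2,s}(\Omega)$,*
$$\Bigl|\int\nabla h\cdot\nabla\psi\,dP-(\nu-Q)h_r\Bigr|\le\mathcal R\,\|h\|_{W^{2,s}}.$$

*(iii) There is a random function $\Lambda$ with $\|\Lambda\|_q=o^*(\tau)$ such that $|\varphi(z)-\psi(y)|\le\Lambda(y)$ for all $y,z\in\Omega$ with $|y-z|\le2r$.*

*(iv) If $d\ge5$ and $q>d$, then $\mathbb E(\operatorname{osc}_\Omega\psi)^q\le Cnr^{2q}$.*

*Proof.* Put $m=q+\frac12$ and $D=\|\xi\|_{2m}^2$. We bound $D$ by a sublinear function of $\|\psi\|_q$, and then $\|\psi\|_q$ in terms of $D$.

*Step 1.* The increasing function $\beta(t)=t|t|^{m-1}$ satisfies, for $u\ge0$,
$$cu^m\le\beta(t+u)-\beta(t)\le Cu(|t|+u)^{m-1}.$$
Let $\pi$ be a $W_{4q}$-optimal coupling of $Q$ and $\nu$. The equality and the inequality for $\varphi$ in (1) give, respectively,
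$$
c\int|\xi|^{2m}dQ\le\nu(\beta\circ\varphi)-Q(\beta\circ\psi)\le C\int|x-y|^2\bigl(|\psi(x)|+|x-y|^2\bigr)^{m-1}d\pi .
$$
Take expectations. Since $\frac1{2q}+\frac{m-1}q=1$, Hölder's inequality and Lemma 1(a) yield
$$D\le C\bigl(w^{2/m}\|\psi\|_q^{1-1/m}+w^2\bigr).\tag{6}$$

*Step 2.* Put $S_t=\mathrm{id}+t\xi$. Taylor's formula gives
$$(\nu-Q)h_r=\int\nabla h_r\cdot\xi\,dQ+\int_0^1(1-t)\int\nabla^2h_r(S_t)[\xi,\xi]\,dQ\,dt.$$
The first term differs from $\int\nabla h\cdot\xi\,dP$ by at most $Cr\|\xi\|_{L^q}\|h\|_{W^{2,s}}$. The second is at most $C\|h\|_{W^{2,s}}\int_0^1\|\sigma_t\|_{L^q(\mathbb R^d)}dt$ in absolute value, where
$$\sigma_t(z)=n\int_E|\xi|^2dQ,\qquad E=\{x\in\Omega:|S_t(x)-z|<r\}.$$

Monotonicity of $S$ gives
$$|S_t(x)-S_t(x')|^2\ge(1-t)^2|x-x'|^2+t^2|S(x)-S(x')|^2.$$
Thus $E$ or $S(E)$ has diameter at most $4r$. In both cases, $nQ(E)\le CN(S(x))$ for all $x\in E$. Jensen's inequality and integration in $z$ yield
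$$\int\sigma_t^q\,dz\le C\int|\xi|^{2q}N(S)^{q-1}dQ.$$
Since $m>q$, Hölder's inequality and Lemma 1(c) bound the expectation by $CD^q$. So the inequality in (ii) holds with $\|\mathcal R\|_q\le C(r^2+D)$.

*Step 3.* Take $h=Gg$ with $g$ bounded and $\|g\|_{L^s}\le1$. Then $\int\nabla h\cdot\nabla\psi\,dP=P(g\psi)$ and
$$(\nu-Q)h_r=-\int\Delta\bar h\;\Gamma*\eta_r*(\nu-Q).$$
Duality, (3) and Lemma 1(b) give $\|\psi\|_q\le C(\tau+r^2+D)$. The left side is finite, so (6) and Young's inequality yield $\|\psi\|_q\le C\tau$. Then (6) gives $D=o^*(\tau)$. This proves (i) and (ii).

*Step 4.* Morrey's inequality gives $|\psi(x)-\psi(y)|\le|x-y|L(y)$, where $L^{d+1}$ is a constant times the maximal function of $|\nabla\bar\psi|^{d+1}$. Moreover, $\|L\|_k\le C\|\xi\|_k$ for $k>d+1$. For $|y-z|\le2r$, the definition of $\varphi$ gives
$$-\tfrac12L(y)^2-2rL(y)\le\varphi(z)-\psi(y)\le2r^2.$$
So (iii) holds with $\Lambda=L^2+2r^2$. Morrey's inequality on balls of radius $r$ also gives
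$$\sup_\Omega|\psi|^q\le Cn\bigl(\|\psi\|_{L^q}^q+r^q\|\xi\|_{L^q}^q\bigr),$$
which proves (iv). ∎

**Corollary 1.** *If $d\le4$, $(Q,\hat P_n)$ is admissible and $g\in L^2(P)$, then*
$$\mathbb E|P(g\psi)-(\hat P_n-Q)(Gg)|=o(\tau).$$

*Proof.* Apply (ii) with $h=Gg$, and note that $\mathbb E|(\hat P_n-Q)(h_r-h)|\le Cn^{-1/2}\|h_r-h\|_{L^2}$. ∎

Finally, let $\Delta_i$ denote the change in a statistic when $X_i$ is replaced by an independent copy $X_i'$. The law of such a change is symmetric. With $\varphi$ the potential for $(P,\hat P_n)$, duality gives
$$\Delta_1T_n\ge\tfrac2n\{\varphi(X_1')-\varphi(X_1)\}.\tag{7}$$

## Appendix C. Dimensions two, three and four

Put
$$K(x,y)=\sum_{k=1}^n\lambda_k^{-1}e_k(x)e_k(y),\qquad U_n=n^{-2}\sum_{i\ne j}K(X_i,X_j).$$
Weyl's law states that $\lambda_k\sim4\pi^2\{k/(\omega_d|\Omega|)\}^{2/d}$, with $\omega_d$ the volume of the unit ball. The Neumann heat kernel is at most $Ct^{-d/2}$ for $t\le1$ (Davies, 1989), so $\sum_{\lambda_k\le\lambda}e_k(x)^2\le C\lambda^{d/2}$. Summation by parts gives
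$$\sup|K|\le Cnw^2,\qquad\sup_x\int K(x,y)^2dP(y)\le Cn\tau^2.\tag{8}$$

**Lemma 2.** *If $d\le4$, then $\operatorname{Var}(T_n-U_n)=o(s_n^2)$.*

*Proof.* Put $u=n^{-1}\sum_iK(X_i,\cdot)$, and let $\Pi$ be the projection on the span of $e_1,\dots,e_n$. We have
$$\|\psi-\Pi\psi\|_2^2\le\lambda_n^{-1}\|\xi\|_2^2=o(\tau^2).$$
For $g$ in that span and $h=Gg$, Proposition 2(ii) gives
$$|P\{g(\psi-u)\}-(\hat P_n-P)(h_r-h)|\le C\mathcal R\|g\|_{L^2}.$$
Since $\|h_r-h\|_{L^2}\le Cr^2\|h\|_{W^{2,2}}$, it follows that
$$\|\Pi\psi-u\|_2^2\le o(\tau^2)+\frac Cn\sum_{k\le n}\|(Ge_k)_r-Ge_k\|_{L^2}^2\le o(\tau^2)+Cr^4=o(\tau^2).$$
Also $\|\psi\|_4+\|u\|_4\le C\tau$, by Proposition 2, (4) and (8). By interpolation, $\Xi=\Lambda+|\psi-u|$ satisfies $\|\Xi\|_3=o(\tau)$.

Let $v=u-n^{-1}K(X_1,\cdot)$. This function depends only on $X_2,\dots,X_n$, and $\sup|u-v|\le Cw^2$. Moreover, $\Delta_1U_n=\frac2n\{v(X_1')-v(X_1)\}$. The Efron–Stein inequality, symmetry and (7) give
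$$
\operatorname{Var}(T_n-U_n)\le n\,\mathbb E\{\Delta_1(T_n-U_n)\}_-^2\le\frac8n\bigl[\|\varphi-v\|_2^2+\mathbb E(\varphi-v)^2(X_1)\bigr].
$$
The first term in brackets is $o(\tau^2)$, because $|\varphi-v|\le\Xi+Cw^2$.

For the second, draw $Y$ from $P$ conditioned on the bin of $X_1$. Then
$$|(\varphi-v)(X_1)|\le\Xi(Y)+|v(Y)-v(X_1)|+Cw^2.$$
By exchangeability and binomial moments,
$$\mathbb E\,\Xi(Y)^2=\mathbb E\int\Xi^2d\tilde P_n\le\|\Xi\|_3^2\,\|d\tilde P_n/dP\|_3=o(\tau^2).$$
The pair $(X_1,Y)$ is independent of $v$, and its density is at most $Cn\mathbf 1\{|x-y|\le2r\}$. Hence
$$\mathbb E|v(Y)-v(X_1)|^2\le Cr^2\|\nabla v\|_2^2\le Cr^2n^{-1}\sum_{k\le n}\lambda_k^{-1}\le Cr^2w^2=o(\tau^2).\qquad∎$$

*Proof of Theorem 1(i)–(ii).* By Lemma 2, we may replace $M_n$ by $U_n/s_n$. We have
$$nU_n=\sum_{k\le n}\lambda_k^{-1}\{(\mathbb G_ne_k)^2-\hat P_ne_k^2\}.$$
The terms with $k>k_0$ have total variance at most $2\sum_{k>k_0}\lambda_k^{-2}$. For $d\le3$ this series converges, and (i) follows from the multivariate central limit theorem.

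Let $d=4$. Weyl's law gives $\mathbb EK(X_1,X_2)^2\sim|\Omega|\log n/(32\pi^2)$, and (8) gives $\mathbb EK(X_1,X_2)^4\le Cn\log n$. Therefore
$$\frac{\sum_k\lambda_k^{-4}+n^{-1}\mathbb EK^4}{(\mathbb EK^2)^2}\to0.$$
This is the condition of Hall (1984, Theorem 1). As shown there, it implies the Lindeberg condition and the convergence of the conditional variances for the martingale increments
$$2n^{-1}(\log n)^{-1/2}\sum_{i<j}K(X_i,X_j),\qquad j\le n.$$
Their sum is $U_n/s_n$, whose variance tends to $|\Omega|/(16\pi^2)$.

Add $n^{-1/2}g(X_j)$ to these increments, with $g$ centred. The cross term in the sum of conditional variances has second moment $O(\|Gg\|_{L^2}^2/\log n)$. The martingale central limit theorem and the Cramér–Wold device give (ii). ∎

## Appendix D. Dimensions five and higher

### D.1. Interaction between two observations

**Lemma 3.** *Let $R$ be the distance between $\{X_1,X_1'\}$ and $\{X_2,X_2'\}$. For all $\varepsilon,A>0$, outside an event of probability $O(n^{-A})$,*
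$$|\Delta_1\Delta_2T_n|\le n^{\varepsilon-2}R^{2-d}.$$

*Proof.* Write $x\preceq y$ for $x\le Cn^{C\varepsilon}y$, where the exponent is a fixed multiple of $\varepsilon$. It suffices to prove the bound with $\preceq$.

*Step 1: interpolation.* Let $\nu_{s,t}$ be obtained from $\hat P_n$ by moving mass $s/n$ from $X_1$ to $X_1'$ and mass $t/n$ from $X_2$ to $X_2'$. Put $F(s,t)=W_2^2(\nu_{s,t},P)$. Denote the atoms by $y_i$. Call the four atoms $1,1',2,2'$ *light* and the others *heavy*. The cell of $y_i$ is the part of $\Omega$ where $i$ attains the maximum defining $\psi$.

Almost surely, no three atoms are collinear. Also, almost surely no hyperplane orthogonal to some $y_i-y_j$ meets $\partial\Omega$ in positive area, since only countably many hyperplanes meet $\partial\Omega$ in positive area. The cell masses are then $C^1$ functions of the weights $\varphi_i$. Their Jacobian is the graph Laplacian $\mathsf L$ with conductances
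$$c_{ij}=a_{ij}/|y_i-y_j|,$$
where $a_{ij}$ is the integral of $\rho$ over the common face. This follows by differentiating under the integral, as in Kitagawa, Mérigot and Thibert (2019). The graph is connected because $\Omega$ is. By the inverse function theorem, on $(0,1)^2$,
$$\partial_sF=\tfrac2n(\varphi_{1'}-\varphi_1),\qquad\partial_s\partial_tF=\tfrac2{n^2}(\mathbf 1_{1'}-\mathbf 1_1)^\top\mathsf L^+(\mathbf 1_{2'}-\mathbf 1_2),\tag{9}$$
with $\mathsf L^+$ the pseudo-inverse.

Apply Proposition 2(iv), with $q$ large, to a random $(s,t)$ that maximizes $\operatorname{osc}\psi$ up to a factor of two. Outside an event of probability $O(n^{-A})$, we get $\operatorname{osc}\psi\le\delta^2/2$ for all $(s,t)$, where $\delta=n^\varepsilon r$.

By (9), $|\Delta_1\Delta_2T_n|\le2\delta^2/n$. This proves the claim when $R\le n^\varepsilon\delta$. Assume from now on that $R>n^\varepsilon\delta$.

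By (1), each cell lies within distance $\delta$ of its atom. Its faces lie on the boundary of a convex subset of a ball of radius $\delta$. Hence edges have length at most $2\delta$, and
$$\sum_jc_{ij}|y_i-y_j|^2\le C\delta^d.\tag{10}$$

*Step 2: removing the light atoms.* Eliminating a vertex $k$ by a Schur complement replaces $c_{ij}$ by $c_{ij}+c_{ik}c_{kj}/\sum_lc_{kl}$. This at most doubles the maximal edge length and multiplies the bound in (10) by at most five. Four eliminations give a Laplacian $\tilde{\mathsf L}$ on the heavy atoms that satisfies (10) and has edges of length at most $32\delta$.

The energy $\mathcal E(f)=f^\top\tilde{\mathsf L}f$ is the $\mathsf L$-energy of the harmonic extension of $f$. The value of this extension at a light atom $k$ is $\mu_kf$, where $\mu_k$ is a probability measure on heavy atoms within $8\delta$ of $y_k$. The sets $\{1,1'\}$ and $\{2,2'\}$ are not adjacent. So the bilinear expression in (9) equals
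$$(\mu_{1'}-\mu_1)^\top\tilde{\mathsf L}^+(\mu_{2'}-\mu_2).$$
It remains to show that $|\tilde{\mathsf L}^+_{ij}|\preceq R^{2-d}$ when $|y_i-y_j|\ge R/2$.

*Step 3: a Sobolev inequality.* Extend $f$ harmonically, and subtract a median of the resulting step function on the cells. Put $2^*=2d/(d-2)$ and $Z=n^{-1}\sum_{\text{heavy}}(f_i^+)^{2^*}$. By the maximum principle, the same sum over all atoms is at most $5Z$.

Apply the Sobolev inequality for functions of bounded variation on $\Omega$ to the step function $g=(f^+)^{2(d-1)/(d-2)}$. The Cauchy–Schwarz inequality and (10) give
$$Z^{(d-1)/d}\le C\sum_{i,j}a_{ij}|g_i-g_j|\le C\,\mathcal E(f)^{1/2}(\kappa Z)^{1/2},\qquad\kappa=n\delta^d\preceq1.$$
The same argument applies to $f^-$. For the uniform probability measure on the heavy atoms and centred $f$, we conclude that $\|f\|_{\ell^{2^*}}^2\le C\kappa\,\mathcal E(f)$.

*Step 4: the heat kernel.* Put $n'=n-2$ and $p_t=n'\exp(-tn'\tilde{\mathsf L})$, so that
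$$\tilde{\mathsf L}^+_{ij}=\int_0^\infty\{p_t(i,j)-1\}\,dt.$$
Nash's argument, applied to centred functions, turns Step 3 into $|p_t(i,j)-1|\le C(\kappa/t)^{d/2}$.

For small $t$ we use Davies' method. Let $0<a\le1/\delta$. By (10) and the bound on edge lengths, the logarithmic derivative in $t$ of $\sum_ie^{2a|y_i-y_j|}p_t(i,j)^2$ is at most
$$2n'\max_i\sum_k\tilde c_{ik}\{\cosh(a|y_i-y_k|)-1\}\le C\kappa a^2.$$
Thus $p_t(i,j)\le n\exp(-a|y_i-y_j|+C\kappa a^2t)$. With $a=4\log n/R$, we obtain $p_t(i,j)\le1$ for $t\le t_0=cR^2/(\kappa\log n)$. Consequently,
$$|\tilde{\mathsf L}^+_{ij}|\le t_0+C\kappa^{d/2}t_0^{1-d/2}\preceq R^{2-d}.$$
Integrating (9) over the unit square finishes the proof. ∎

### D.2. Response to a change of density

**Lemma 4.** *Let $(Q,\hat P_n)$ be admissible, $v\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, and let $g\in L^2(P)$ be centred. Then, in mean,*
$$r^{-2}\int\nabla v[\xi,\xi]\,dQ\to\frac{c_d}d\int_\Omega\rho^{1-2/d}\operatorname{div}v,\qquad r^{-2}P(g\psi)\to-\tfrac12P(g\chi).$$

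*Proof.* For small $|t|$, the map $\Psi_t=\mathrm{id}+tv$ is a diffeomorphism. Put $V(t)=W_2^2(\Psi_{t\#}\hat P_n,\Psi_{t\#}Q)$.

When $Q=P$, the variable $V(t)^{1/2}$ is a $Cn^{-1/2}$-Lipschitz function of the sample. By the tensorized Poincaré inequality, its variance is $O(1/n)=o(r^2)$. Together with (2) and (5), this gives, for general $Q$,
$$r^{-2}V(t)\to c_d\int_\Omega\rho^{1-2/d}(\det\nabla\Psi_t)^{2/d}\quad\text{in probability.}$$
Pushing the optimal coupling forward by $\Psi_t$ shows that
$$V(t)\le(1+Ct^2)V(0)+2t\int\nabla v[\xi,\xi]\,dQ+C\int|\xi|^3dQ.$$
The last term is $O(r^3)$ in mean. Divide by $r^2$, let $n\to\infty$, and then let $t\to0$ from either side. This proves the first limit in probability. Proposition 2(i) supplies uniform integrability.

For $h\in C_c^\infty(\mathbb R^d)$ we have $(\hat P_n-Q)h=o(r^2)$ in mean. Taylor's formula and the first limit then give
$$r^{-2}\int\nabla h\cdot\nabla\psi\,dP\to-\frac{c_d}{2d}\int_\Omega\rho^{1-2/d}\Delta h\quad\text{in mean.}$$
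By Proposition 2(ii) and Lemma 1(b), the left side has mean absolute value at most $C\|h\|_{W^{2,2}}$. The limit therefore extends to $h=Gg$.

Finally, suppose that $g=-\rho^{-1}\operatorname{div}(\rho v)$, where $v=\nabla Gg$ or $v$ has compact support in $\Omega$. Integration by parts gives
$$\frac{c_d}d\int_\Omega\rho^{1-2/d}\operatorname{div}v=\frac{c_d}d\Bigl\{-P(g\rho^{-2/d})+\frac d2\int v\cdot\nabla\rho^{-2/d}\,dP\Bigr\}=P(g\chi).\tag{11}$$
This proves the second limit. ∎

### D.3. Proof of Theorem 1(iii)

Write $M_n=n^{-1/2}\sum_kH_k(X_k)$, where
$$H_k(x)=nr^{-2}\bigl\{\mathbb E[T_n\mid X_1,\dots,X_{k-1},X_k=x]-\mathbb E[T_n\mid X_1,\dots,X_{k-1}]\bigr\}.$$
By (1), $\mathbb E|\varphi(X_1)|^q=\|\psi+\frac12|\xi|^2\|_q^q$. So (7), symmetry and Proposition 2 give $\|H_k\|_q\le C_q$ for all $q$. In particular, $\operatorname{Var}M_n\le C$.

For the next two parts let $g$ be centred and Lipschitz, and put $V_k=P(H_k+g)^2$. The lower bound will not depend on $g$, so both parts extend to $L^2(P)$ by density.

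*Lower bound on the variance.* Let $f(x)$ be $nT_n$ with $X_k$ replaced by $x$. Since $T_n$ is an infimum over partitions of $\Omega$, the function $f(x)-|x|^2$ is concave.

Fix $j<k$. When $x=X_j$, the double atom receives a cell $E$ of mass $2/n$. For a unit vector $e$, split $E$ at a median $m_e$ of $e\cdot y$. Assigning the corresponding half to $X_j\pm te$ gives
$$f(X_j+te)+f(X_j-te)-2f(X_j)\le2t^2-2tn\int_E|e\cdot y-m_e|\,dP(y).$$
The average over $e$ of $n\int_E|e\cdot y-m_e|\,dP$ is at least
$$cn^2\iint_{E\times E}|y-y'|\,dP\,dP\ge c_0r,$$
because $\rho$ is bounded. By concavity, the mean of $f$ over the sphere of radius $t$ around $X_j$ has derivative at most $2t-c_0r$.

This bound survives integration over $X_{k+1},\dots,X_n$. So, for large $n$, the spherical means of $H_k+g$ decrease at rate at least $c_0/(4r)$ for $t\le c_0r/4$, as long as the spheres lie in $\Omega$. Each ball $B(X_j,c_0r/4)\subset\Omega$ therefore contributes at least $c/n$ to $V_k$.

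The expected number of such balls that meet none of the others is at least $c(k-1)$. Hence
$$\operatorname{Var}(M_n+\mathbb G_ng)=n^{-1}\sum_k\mathbb EV_k\ge c.$$

*Asymptotic normality.* For $j<k$, the variable $\Delta_jH_k(X_k)$ is, up to sign, $nr^{-2}$ times a conditional expectation of $\Delta_j\Delta_kT_n$. Lemma 3 gives
$$|\Delta_jH_k(x)|\le Cn^{\varepsilon-1}r^{-2}\bigl(1+|x-X_j|^{2-d}+|x-X_j'|^{2-d}\bigr),$$
up to an error whose moments decay faster than any power of $n$. The expression in parentheses is bounded in $L^a(P)$ for $1<a<d/(d-2)$.

Hölder's inequality and the moment bounds on $H_k$ yield $\mathbb E(\Delta_jV_k)^2\le Cn^{2\varepsilon-2}r^{-4}$. By the Efron–Stein inequality,
$$\max_k\operatorname{Var}V_k\le Cn^{2\varepsilon-1+4/d}\to0$$
for small $\varepsilon$. So the sum $n^{-1}\sum_kV_k$ of conditional variances concentrates at its mean. Lyapunov's condition holds because $\|H_k+g\|_4\le C$. The martingale central limit theorem applies.

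*Covariance.* The functions $g=-\rho^{-1}\operatorname{div}(\rho v)$ with $v\in C_c^\infty(\Omega;\mathbb R^d)$ are dense among the centred functions in $L^2(P)$. It suffices to consider those.

The statistic $T_n$ is Lipschitz in $X_i$. Almost everywhere, its gradient is $2\int\xi\,dP$, the integral being taken over the cell of $X_i$. Integrating by parts in each $X_i$, as in Feng and Mordant (2026), we obtain
$$
\operatorname{Cov}(M_n,\mathbb G_ng)=2r^{-2}\,\mathbb E\int v(S)\cdot\xi\,dP
=2r^{-2}\,\mathbb E\Bigl\{P(g\psi)+\int\nabla v[\xi,\xi]\,dP\Bigr\}+O(r).
$$
By Lemma 4 and (11), the limit is $-P(g\chi)+2P(g\chi)=P(g\chi)$. ∎

## References

- Adolfsson, V. and Jerison, D. (1994). $L^p$-integrability of the second order derivatives for the Neumann problem in convex domains. *Indiana Univ. Math. J.* 43.
- Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173.
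- Barthe, F. and Bordenave, C. (2013). Combinatorial optimization over two random point sets. *Séminaire de Probabilités XLV*.
- Beran, R. (1997). Diagnosing bootstrap success. *Ann. Inst. Statist. Math.* 49.
- Davies, E. B. (1989). *Heat Kernels and Spectral Theory*. Cambridge University Press.
- del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. *Ann. Probab.* 47.
- Dereich, S., Scheutzow, M. and Schottstedt, R. (2013). Constructive quantization: approximation by empirical measures. *Ann. Inst. H. Poincaré Probab. Statist.* 49.
- Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
- Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
- Goldman, M. and Huesmann, M. (2022). A fluctuation result for the displacement in the optimal matching problem. *Ann. Probab.* 50.
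- González-Sanz, A., Mordant, G. and Sheng, S. (2026). Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.
- Grisvard, P. (1985). *Elliptic Problems in Nonsmooth Domains*. Pitman.
- Hall, P. (1984). Central limit theorem for integrated square error of multivariate nonparametric density estimators. *J. Multivariate Anal.* 14.
- Hallin, M., Mordant, G. and Segers, J. (2021). Multivariate goodness-of-fit tests based on Wasserstein distance. *Electron. J. Stat.* 15; arXiv:2003.06684.
- Huesmann, M. and Wachtel, A. (2026). Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.
- Kitagawa, J., Mérigot, Q. and Thibert, B. (2019). Convergence of a Newton algorithm for semi-discrete optimal transport. *J. Eur. Math. Soc.* 21.
- Ledoux, M. (2017). On optimal matching of Gaussian samples. *Zap. Nauchn. Sem. POMI* 457.
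- Ledoux, M. (2019). A fluctuation result in dual Sobolev norm for the optimal matching problem. Manuscript.
- Letrouit, C. and Manole, T. (2026). Sharp stability of Brenier potentials and its link to Poincaré inequalities. arXiv:2610.37659.
- Manole, T. and Ramdas, A. (2023). Martingale methods for sequential estimation of convex functionals and divergences. *IEEE Trans. Inform. Theory* 69.
- Robins, J. M., van der Vaart, A. and Ventura, V. (2000). Asymptotic distribution of P values in composite null models. *J. Amer. Statist. Assoc.* 95.
- van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.
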